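# Helicoids with handles in the Thurston geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that each of $\mathbf H^3$, $\mathbf H^2\times\mathbf R$, $\mathrm{Nil}_3$, $\widetilde{\mathrm{SL}}_2$ and $\mathrm{Sol}_3$ contains complete, properly embedded minimal surfaces of every genus with a single, helicoidal end. The surfaces exist for all sufficiently small pitches. In $\mathbf H^3$, $\mathbf H^2\times\mathbf R$ and $\widetilde{\mathrm{SL}}_2$ they are asymptotic to the standard helicoid. The construction requires neither rotational symmetry nor a curvature hypothesis.

---

The helicoid is the only nonflat, properly embedded, simply connected minimal surface in Euclidean space, by a theorem of Meeks and Rosenberg [MR05a]. One can, however, add handles to it. Hoffman, Karcher and Wei [HKW93] found a helicoid with one handle, and the existence of an embedded example was proved by Weber, Hoffman and Wolf [WHW09] and again by Hoffman and White [HW08]. Hoffman, Traizet and White [HTW16] obtained every genus, in Euclidean space and in $\mathbf S^2\times\mathbf R$.

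The five other noncompact Thurston geometries also contain helicoids. Four of them have screw motions, and in $\mathrm{Sol}_3$ helicoids were constructed by Desmonts [Des15]. To our knowledge, no helicoid with handles has been constructed in any of the five. Properly embedded minimal surfaces of positive genus are known in $\mathbf H^3$ [MW14] and in $\mathbf H^2\times\mathbf R$ [MMR14], but they are of a different kind. In $\mathrm{Nil}_3$ and $\mathrm{Sol}_3$ there are embedded minimal annuli [DH09, Des15]. We know of no earlier one-ended example of finite positive genus in these two spaces or in $\widetilde{\mathrm{SL}}_2$.

Our main result is:

**Theorem 1.** *For every $g\ge1$, each of $\mathbf H^3$, $\mathbf H^2\times\mathbf R$, $\mathrm{Nil}_3$, $\widetilde{\mathrm{SL}}_2$ and $\mathrm{Sol}_3$ contains a complete, properly embedded minimal surface of genus $g$ with one helicoidal end.*

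The precise statements are in section 2. They require small pitch, and we do not determine how large the pitch can be.

At the scale of a small pitch, each of these spaces is nearly Euclidean. But the Euclidean examples of higher genus are not known to be nondegenerate, and the perturbation is not small at infinity. We therefore use a degree argument. We transplant an arbitrarily large piece of the given space into $\mathbf S^2\times\mathbf R$ and deform the metric to the product metric, for which a mod 2 count is available from [HTW16]. We count only surfaces whose handles are all close to the axes, and show that this class is open and closed during the deformation. (Degrees of open and closed classes of minimal surfaces are also used in [HMW26].) Closedness rests on a bound for the positions of the handles in Euclidean space.

The paper has two parts. Part I constructs the surfaces, assuming that bound. Part II proves the bound and does not use part I. An appendix collects some general results.

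# Part I: Construction of the surfaces

## 1. Preliminaries

**Admissible metrics.** Let $(r,\theta,z)$ be cylindrical coordinates on $\mathbf R^3$. Let $X,Y,Z$ be the coordinate axes, and let $\rho_X,\rho_Y,\rho_Z$ be the half-turns about them. A smooth metric $\gamma$ is *admissible* if it is invariant under vertical translations and the three half-turns, and if the horizontal planes are minimal. After rescaling the coordinates, we assume that $\gamma$ is Euclidean at the origin $O$. A tangent plane is *vertical* if it contains $\partial_z$.

A translation-invariant metric can be written
$$\gamma=n^2dz^2+m(dp+V\,dz,\ dp+V\,dz),\qquad p=(x,y),$$
where $n$ is a positive function, $m$ a metric and $V$ a vector field on the plane. The horizontal planes are minimal exactly when $\operatorname{div}_mV=0$, that is, when the one-form $\beta=\iota_V\,dA_m$ is closed. The half-turns are isometries exactly when $n,m,\beta$ are invariant under the reflections of the plane in $X$ and $Y$. These conditions are linear in $(n,m,\beta)$. The *segment* between two metrics is the path obtained by interpolating these triples.

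We call $\gamma$ *$\varepsilon$-flat* if, on $\{r\le1/\varepsilon\}$, its triple is within $\varepsilon$ of the Euclidean triple in $C^{\lceil1/\varepsilon\rceil}$. This condition is preserved along segments.

**Examples.** The rotationally invariant metrics
$$dr^2+\ell(r)^2d\theta^2+w(r)^2\bigl(dz+a(r)\,d\theta\bigr)^2\tag{1}$$
are admissible, since every point of a horizontal plane lies on the axis of a half-turn contained in that plane. They include the following, where $\tau\ne0$.

| Space | $\ell$ | $w$ | $a$ |
|---|---|---|---|
| $\mathbf H^3$ | $\sinh r$ | $\cosh r$ | $0$ |
| $\mathbf H^2\times\mathbf R$ | $\sinh r$ | $1$ | $0$ |
| $\widetilde{\mathrm{SL}}_2$ | $\sinh r$ | $1$ | $4\tau\sinh^2(r/2)$ |
| $\mathrm{Nil}_3$ | $r$ | $1$ | $\tau r^2$ |

The metrics $dz^2+(dx+b_1y\,dz)^2+(dy+b_2x\,dz)^2$ are also admissible. The choice $b_1=b_2=1$ gives $\mathrm{Sol}_3$.

**Helicoids.** Let $f(r,\theta)$ be smooth for $r$ in an interval $I$ and $\theta\in\mathbf R$. The *double spiral* of $f$ is the union of the multigraph $z=f(r,\theta)$ and its image under $\rho_Z$. Its sheets have heights $f(r,\theta+j\pi)$, $j\in\mathbf Z$. A surface is a double spiral *over $I$* if its part in $\{r\in I\}$ has this form.

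A *helicoid of slope $c$*, or pitch $2\pi c$, is a properly embedded minimal surface $H\supset Z$ such that $H\setminus Z$ is the double spiral of a function $F$ with
$$F(r,-\theta)=-F(r,\theta),\qquad F(r,\theta+\pi)=F(r,\theta)+\pi c,\qquad |F-c\theta|\le \pi c/2 .$$
In particular $F(r,j\pi/2)=j\pi c/2$. For a metric of the form (1), $F=c\theta$ defines the *standard* helicoid. The component of the complement of $H$ containing the positive $y$-axis is
$$H^+=\{F-\pi c<z<F\}.$$
The function $\theta$ is single-valued on $H^+$.

## 2. The main theorems

**Theorem 2.** *Let $\gamma$ be an admissible metric and let $g\ge1$. There are $\Lambda,c_0>0$ such that, for each $c\in(0,c_0)$, there exist a helicoid $H$ of slope $c$ and a properly embedded minimal surface $M=M_c$ in $(\mathbf R^3,\gamma)$ with the following properties.*

1. *$M$ is connected, has genus $g$, and has one end.*
2. *$M$ is invariant under $\rho_X,\rho_Y,\rho_Z$, and $M\cap H=X\cup Z$.*
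3. *Over $r>\Lambda c$, the surface $M$ is the double spiral of a function $f$ that is odd in $\theta$ and satisfies $0<F-f<\pi c$ for $\theta>0$.*
4. *As $c\to0$, the surfaces $c^{-1}M_c$ subconverge smoothly to properly embedded, one-ended minimal surfaces of genus $g$ in Euclidean space.*

*If $\gamma$ is rotationally invariant, then $H$ is the standard helicoid.*

Theorem 1 follows by applying theorem 2 to the examples above.

**Theorem 3.** *In $\mathbf H^3$, $\mathbf H^2\times\mathbf R$ and $\widetilde{\mathrm{SL}}_2$, the surface $M$ can be chosen so that $\operatorname{dist}(p,H)\to0$ as $p\to\infty$ in $M$.*

Both proofs use the following estimate, which is proved in part II.

**Theorem 4.** *For each $g\ge1$ there is a $\Lambda_0$ with the following property. Let $H$ be the standard helicoid of slope $1$ in Euclidean space. Let $M$ be a properly embedded minimal surface such that*

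1. *$M\cap H=X\cup Z$;*
2. *$\rho_Y$ preserves $M$ and its orientation, has $2g+1$ fixed points on $M$, and has quotient homeomorphic to a plane;*
3. *outside some cylinder about $Z$, the surface $M$ is the double spiral of a function $f$, odd in $\theta$, with $0<\theta-f<\pi$ for $\theta>0$.*

*Then $M$ has no vertical tangent plane in $\{r\ge\Lambda_0\}$.*

From now on helicoids have slope $1$.

## 3. Existence of limits

We will also work in $\mathbf S^2\times\mathbf R$, where $\mathbf S^2$ has radius $R$ and $(r,\theta)$ are polar coordinates about $O$. There $X$ and $Y$ are great circles. We write $O^*$ and $Z^*$ for the point and line antipodal to $O$ and $Z$, and $\mu$ for the reflection $r\mapsto\pi R-r$.

**3.1. Proposition.** *For each $\Lambda\ge1$ there is an $\varepsilon(\Lambda)>0$ with the following property. Let $\gamma_k$ be translation-invariant, $\varepsilon(\Lambda)$-flat metrics converging smoothly to $\gamma$, either on cylinders that exhaust $\mathbf R^3$, or on $\mathbf S^2\times\mathbf R$. In the second case assume that all metrics and surfaces are $\mu$-invariant. Let $M_k$ be properly embedded $\gamma_k$-minimal surfaces of locally bounded genus such that*

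- (i) *$M_k$ contains $Z$ and is $\rho_Z$-invariant;*
- (ii) *over $r>\Lambda$ (respectively $\Lambda<r<\pi R-\Lambda$), $M_k$ is the double spiral of a function $f_k$ with $|f_k-\theta|\le2\pi$;*
- (iii) *for each $k$, the area of $M_k\cap\{r\le2\Lambda,\ |z-z_0|\le1\}$ is a bounded function of $z_0$.*

*Then a subsequence converges smoothly, with multiplicity one, to a connected, properly embedded minimal surface $M$ satisfying (i)–(iii).*

*In the case of $\mathbf R^3$, the limit has one end. If moreover $\gamma$ is Euclidean and $M$ has genus zero, then $M$ is a vertical translate of the standard helicoid.*

*Proof.* By A.3, we may assume that the $f_k$ converge smoothly to some $f$. If two sheets of its double spiral touched, they would coincide, and $f$ would be periodic in $\theta$. This contradicts (ii). So the convergence has multiplicity one outside the cylinders. Also by A.3, the area of $M_k\cap\{\frac32\Lambda\le r\le2\Lambda,\ |z-z_0|\le1\}$ is bounded independently of $k$ and $z_0$.

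Let $\eta(r)$ equal $1$ for $r\le\frac32\Lambda$ and $0$ for $r\ge2\Lambda$, and let $\phi=1/\cosh\bigl((z-z_0)/(10\Lambda)\bigr)$. In Euclidean space, the divergence of $r\partial_r$ along any plane is at least $1$. Hence, if $\varepsilon(\Lambda)$ is small, the divergence of $\phi\eta\,r\partial_r$ along any plane is at least $\phi/2$ where $r\le\frac32\Lambda$, and at least $-C\phi$ elsewhere. By (iii), the first variation formula applies to this field and gives
$$\int_{M_k\cap\{r\le\frac32\Lambda\}}\phi\ \le\ C\int_{M_k\cap\{\frac32\Lambda\le r\le2\Lambda\}}\phi .\tag{2}$$
Thus the bound in (iii) is independent of $k$, and A.1 provides a smooth limit $M$.

Inequality (2) holds for each component of $M$. So each component meets the region where the multiplicity is one, and the convergence is smooth everywhere. The component containing $Z$ is $\rho_Z$-invariant, and therefore contains both halves of the double spiral. Hence $M$ is connected.

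Now suppose $M\subset\mathbf R^3$. Let $K=\{r\le s,\ |z|\le s\}$ with $s>3\Lambda$, and let $E$ be an unbounded component of $M\setminus K$. Suppose $E\cap\{r>\Lambda\}$ is bounded. Then (2) holds for $E$ up to a boundary term, and its right side tends to $0$ as $|z_0|\to\infty$. By monotonicity, its left side does not tend to $0$ if $z_0$ runs through the heights of points of $E$. This contradiction shows that $E\cap\{r>\Lambda\}$ is unbounded.

By (ii), each half of the double spiral has just one unbounded component outside $K$. The component of $M\setminus K$ containing the top of $Z$ is $\rho_Z$-invariant, so it contains both. Thus $M$ has one end.

In the Euclidean case, if $M$ has genus zero then it is a helicoid by [MR05a]. Properties (i) and (ii) determine its axis and slope. ∎

## 4. Periodic examples in $\mathbf S^2\times\mathbf R$

Let $G$ be the group generated by $\rho_X$, $\rho_Y$ and $\mu$. Let $\mathcal G$ be the set of $\varepsilon$-flat metrics on $\mathbf S^2\times\mathbf R$ that are invariant under $G$ and under vertical translations, and for which the horizontal spheres are minimal. This set contains the segment between any two of its elements. We always take $R$ so large that $\pi R>4/\varepsilon$ and the product metric $\gamma_0$ belongs to $\mathcal G$. Helicoids are defined as before, and now contain $Z\cup Z^*$.

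**4.1. Lemma.** *If $\varepsilon$ is small, each $\gamma\in\mathcal G$ has a unique helicoid $H_\gamma$. It is $G$-invariant and depends continuously on $\gamma$. As $\varepsilon\to0$, it converges smoothly on compact sets to the standard Euclidean helicoid.*

*Proof.* A helicoid is determined by $F$ on the lune $0\le\theta\le\pi/2$, where the boundary values are $0$ and $\pi/2$. The area integrand for graphs is strictly convex in the gradient and has bounded derivative. Given two solutions, multiply the difference of their equations by their difference and integrate by parts. The two vertices contribute nothing, because the solutions are bounded. This proves uniqueness, and hence $G$-invariance.

For existence we use continuity along the segment from $\gamma_0$ to $\gamma$. Closedness follows from proposition 3.1 and A.3.

For openness, let $D$ be the compact disk in $H$ lying over the lune. The Jacobi field $J=\langle\nu,\partial_z\rangle$ is positive on the whole multigraph of $F$, so $D$ is strictly stable. A normal field on $H$ that is invariant under $G$ and under translation by $\pi$ vanishes on $\partial D$. The implicit function theorem therefore gives invariant minimal surfaces for nearby metrics, and they contain $\partial D$. By the Hopf lemma, $\nabla J\neq0$ along the axes, so these surfaces are again nowhere vertical off the axes. Comparison with horizontal spheres gives $0\le F\le\pi/2$ on the lune.

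The remaining assertions follow from uniqueness and proposition 3.1. ∎

Fix $g\ge1$, a number $\Lambda$, and a height $h\in2\pi\mathbf N$. Let $B$ be the union of the translates of $X$ to heights $h$ and $-h$. For $\gamma\in\mathcal G$ and $H=H_\gamma$, let $\mathcal M(\gamma)$ be the set of compact, embedded, $G$-invariant minimal surfaces $M\subset\{|z|\le h\}$ with boundary $B$ such that:

- **(a)** $M\cap H=B\cup X\cup\bigl((Z\cup Z^*)\cap\{|z|\le h\}\bigr)$.
- **(b)** $M$ is connected, $\rho_Y$ preserves its orientation and has $4g+2$ fixed points on it, and $M/\rho_Y$ is a disk.
- **(c)** Over $\Lambda\le r\le\pi R-\Lambda$, the surface $M$ is the union of a smooth multigraph $z=f(r,\theta)$, $|\theta|\le h$, and its image under $\rho_Z$. Here $f$ is odd in $\theta$, $f(r,h)=h$, and $0<F-f<\pi$ for $0<\theta<h$.
- **(d)** Near $O$, the quadrant of $M$ between the positive $x$- and $z$-axes lies in $H^+$ if $g$ is even, and outside $H^+$ if $g$ is odd.

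Schwarz reflection in $B$ extends $M$ to a properly embedded surface $\widehat M$ of period $2h$. It satisfies (i)–(iii) of proposition 3.1. Two further properties will be needed.

First, $M\cap\{z>0\}$ embeds in the disk $M/\rho_Y$. Gluing it to its reflected copy along one circle, we see that
$$\widehat M\cap\{0<z<2h\}\ \text{ has genus zero.}\tag{3}$$

Second, the tangent plane at a fixed point of $\rho_Y$ is vertical. By (c) and the symmetry $\mu$, exactly $2g+1$ of the fixed points lie in $\{r<\Lambda\}$.

**4.2. Theorem.** *Given $g$, there are $\Lambda$, $\varepsilon\le\varepsilon(\Lambda)$, $R$ and $h_0$ such that $\mathcal M(\gamma)$ is nonempty for all $\gamma\in\mathcal G$ and all $h\in2\pi\mathbf N$ with $h\ge h_0$.*

We prove this in sections 7 and 8. First we deduce theorems 2 and 3 from it.

## 5. The proof of theorem 2

**5.1. Lemma.** *Let $M_k\in\mathcal M(\gamma_k)$ with $h_k\to\infty$ and $\varepsilon\le\varepsilon(\Lambda)$. Suppose that, after radial changes of coordinates fixing $\{r\le3\Lambda\}$, the $\gamma_k$ converge smoothly on compact sets to a metric on $\mathbf R^3$. Then a subsequence of $(H_{\gamma_k},M_k)$ converges smoothly to a pair $(H,M)$ satisfying (1)–(3) of theorem 2 with $c=1$. Moreover, $\rho_Y$ has $2g+1$ fixed points on $M$, and $M/\rho_Y$ is a plane.*

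*Proof.* Proposition 3.1 and A.3 give a helicoid $H$ and a connected, one-ended limit $M$. Since $\rho_Y$ preserves orientation, $M$ meets $Y$ transversely. Hence it meets $Y$ in exactly $2g+1$ points. Compact subsets of $M/\rho_Y$ embed in a disk, and $M/\rho_Y$ has one end, so it is a plane. By the Riemann–Hurwitz formula, $M$ has genus $g$.

In particular $M\ne H$. Distinct connected minimal surfaces cross wherever they meet, and a crossing persists under perturbation. Therefore $M\cap H=X\cup Z$. This also makes the limiting inequalities in (c) strict. ∎

*Proof of theorem 2.* Take the constants from theorem 4.2. Dilate the coordinates and the metric by $1/c$. For small $c$ the resulting metric $\gamma_c$ is $\varepsilon$-flat. Write its one-form as $\beta=d\psi$, with $\psi$ invariant under both reflections.

Given a large radius $r_*$, map the disk $\{r\le r_*+1\}$ radially onto $\{r\le\pi R/4\}\subset\mathbf S^2$, by a diffeomorphism that is the identity for $r\le1/\varepsilon$. Transplant $n,m,\psi$, use a radial cutoff to join them to the product data beyond $r_*$, and extend by $\mu$. This gives a metric in $\mathcal G$ that contains an isometric copy of the cylinder $\{r\le r_*\}$ of $\gamma_c$.

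Choose a surface in $\mathcal M$ for this metric, and let $r_*,h\to\infty$. Lemma 5.1 gives (1)–(3). If $\gamma$ is rotationally invariant, so are the transplanted metrics, and their helicoids are standard by uniqueness.

Finally, $\gamma_c$ tends to the Euclidean metric as $c\to0$. Proposition 3.1 and the first paragraph of the proof of lemma 5.1 then give (4). ∎

## 6. The proof of theorem 3

After dilation, the metric still has the form (1). Put
$$q=\frac1{\ell w^2}+\frac{1+|a|}{\ell^2w}.$$
In each of the three spaces, $(\ell w)'>0$, $q\to0$, and $w(r)\int_r^\infty q\to0$ as $r\to\infty$.

The area density of $z=\theta-\varphi(r)$ is $\bigl(\ell^2+w^2(1+a)^2+\ell^2w^2\varphi'^2\bigr)^{1/2}$. This surface is therefore minimal for $r>\Lambda$ if
$$-\varphi'=\frac{\kappa\sqrt{\ell^2+w^2(1+a)^2}}{\ell w\sqrt{\ell^2w^2-\kappa^2}},\qquad \kappa=\ell(\Lambda)w(\Lambda).\tag{4}$$
Where $\ell w\ge2\kappa$, the right side is at most $2\kappa q$. Let $\varphi$ be the solution with $\varphi(\infty)=0$. It is continuous at $\Lambda$, its derivative tends to $-\infty$ there, and $w\varphi\to0$ at infinity.

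We now make a particular choice of the metrics in section 5. Keep $\ell,w,a$ unchanged for $r\le r_*$. On $[r_*,r_*+1]$, increase $\ell$ and $w$ to a large constant $\lambda$ and bring $a$ to $0$, keeping $q\le2q(r_*)$. Leave them constant up to $L=r_*+1+\lambda^2$, and double across $r=L$. After a radial change of coordinates, this metric belongs to $\mathcal G$. Let $\varphi_*$ solve (4) for this metric, with $\varphi_*(L)=0$. Since
$$\int_{r_*}^Lq\le2q(r_*)+2/\lambda,$$
we have $\varphi_*\to\varphi$ as $r_*,\lambda\to\infty$.

Take a surface in $\mathcal M$ and put $u=\theta-f$. On $[\Lambda,L]\times[0,h]$, the function $u-\varphi_*$ cannot attain its maximum at $r=\Lambda$, because $\varphi_*'=-\infty$ there. Also $u=0$ for $\theta=0$ and $\theta=h$. The maximum principle gives
$$u\le\varphi_*+\max_\theta u(L,\theta).$$

For fixed $h$, the last term tends to $0$ as $\lambda\to\infty$. Indeed, in the coordinates $((r-L)/\lambda,\theta,z)$ the central region is Euclidean up to scale. Any limit of the periodic extensions of $f$ is an entire minimal graph with $f-\theta$ bounded and $f=0$ on $\theta=0$. By Bernstein's theorem, it is $f=\theta$.

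Choosing $\lambda$ large in terms of $r_*$ and $h$, we obtain a limit $M$ with
$$|f-\theta|\le\varphi(r)\qquad\text{for }r>\Lambda.\tag{5}$$
Thus $\operatorname{dist}(p,H)\to0$ as $r(p)\to\infty$.

It remains to show that $u=\theta-z$ tends to $0$ on $S=M\cap H^+$ as $\theta\to\infty$; the symmetries take care of the rest of $M$. Suppose the upper limit is $b>0$, and choose points $p_k\in S$ realizing it. By (5), $r(p_k)$ is bounded.

Apply screw motions of $H$ that bring $\theta(p_k)$ to $0$. By proposition 3.1, a subsequence of the images of $S$ converges to a minimal surface $S'$ bounded by $Z$, on which $0\le u\le b$. At $p=\lim p_k$, the surface $S'$ is tangent to the half-helicoid $\{u=b\}$ and lies on one side of it. By the strong maximum principle, or by the Hopf lemma if $p\in Z$, it contains that half-helicoid. This contradicts (5). ∎

## 7. The product metric

In this section $H$ is the standard helicoid. For a $G$-invariant metric $\gamma$ in which $H$ is minimal, define $\mathcal H(\gamma)$ in the same way as $\mathcal M(\gamma)$, but replace (c) by the weaker condition

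- **(c′)** $M\cap H^+$ meets the top boundary circle along the semicircle $\theta=h$.

The surfaces in $\mathcal H(\gamma)$ are the Schwarz extensions of the $\mu$-invariant "$Y$-surfaces" of [HTW16] that have $2g$ points on the positive half of $Y$ and sign $(-1)^g$. We need three facts from that paper, cited with the numbering of the arXiv version.

**(H1)** [Theorem 7.1, corollary 7.2, proof of proposition 7.4.] There are $G$-invariant metrics $\gamma^i\to\gamma_0$, for which $H$ is minimal, such that $\mathcal H(\gamma^i)$ has a finite, odd number of elements. None of these has a nonzero $G$-invariant Jacobi field vanishing on $B$. Every sequence $M^i\in\mathcal H(\gamma^i)$ subconverges smoothly to an element of $\mathcal H(\gamma_0)$.

**(H2)** [Corollary 13.2, theorem 14.1.] For fixed $R$, the surfaces in $\mathcal H(\gamma_0)$ have uniformly bounded area in unit balls. As $h\to\infty$, they subconverge smoothly to properly embedded surfaces of genus $2g$, with the same symmetries and sign and with helicoidal ends. Call these limits *nonperiodic examples*.

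**(H3)** There are $\Lambda_1,R_1$ such that, for $R\ge R_1$, every nonperiodic example is a double spiral over $\Lambda_1\le r\le\pi R-\Lambda_1$, with $f$ odd and $0<\theta-f<\pi$ for $\theta>0$.

Here is how (H3) is read off from [HTW16]. By theorems 5 and 7 there, every limit of nonperiodic examples as $R\to\infty$ has genus $g$ and meets $Y$ in $2g+1$ points. By the symmetry $\mu$, all $4g+2$ points on $Y$ therefore stay within a bounded distance of $O$ or $O^*$. Theorems 15.9 and 15.12 and corollary 15.13 then give the double spiral.

**7.1. Proposition.** *If $\Lambda\ge\Lambda_1$, $R\ge R_1$, and $h$ is large enough, then $\mathcal H(\gamma_0)=\mathcal M(\gamma_0)$.*

*Proof.* We must derive (c) for $M\in\mathcal H(\gamma_0)$. First we show that $M$ has no vertical tangent plane over $\Lambda\le r\le\pi R-\Lambda$.

Otherwise there are such points $p_k\in M_k$ with $h_k\to\infty$. By (H2) and (H3), their heights are unbounded, and we may assume $z(p_k)\to\infty$. Translate the $\widehat M_k$ by multiples of $2\pi$ so that the heights become bounded. By (H2), (3) and A.1, a subsequence converges to a properly embedded minimal surface of genus zero containing $Z\cup Z^*$. As in the proof of [HTW16, theorem 14.1], it is connected and unstable, so the convergence is smooth.

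The limit has finitely many ends [MR05b], hence exactly two [Ros02]. A properly embedded minimal annulus containing a vertical line is a helicoid or a vertical cylinder [HW11]. Our limit is not a vertical cylinder, since it crosses $H$ only along the axes and at most one circle. So it has no vertical tangent plane off the axes, a contradiction.

Now count the sheets of $M\cap H^+$ over a point $(r,\theta)$ of this region. The number changes only across the boundary arcs $\theta=0,\pi,h,\pi-h$, and it changes by one. For $-\pi\le\theta\le2\pi$, the sheets are as in (H3) when $h$ is large. Hence there is exactly one sheet for $\pi<\theta<h$. There is none for $\theta>h+\pi$, so that sheet ends at $\theta=h$. Together with the symmetries, this gives (c). ∎

## 8. Deforming the metric

**8.1. Lemma.** *Let $M\in\mathcal M(\gamma)$. Every $G$-invariant surface with boundary $B$ that is sufficiently $C^2$-close to $M$ lies in $\{|z|\le h\}$ and satisfies (a)–(d), with respect to any helicoid sufficiently $C^2$-close to $H_\gamma$.*

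*Proof.* By the maximum principle, $M$ meets the spheres $z=\pm h$ only along $B$, and does so transversely. Invariance forces a nearby surface to contain the curves listed in (a).

If the difference of two minimal graphs vanishes to order $d$ at a point, then $2d$ arcs of intersection emanate from that point. Apply this to $\widehat M$ and $H_\gamma$. The intersection is transverse except where two of the curves in (a) cross. At such a point, use the two curves as coordinate axes $s_1,s_2$. The difference of the graphs is then $s_1s_2$ times a nonvanishing function.

Both descriptions persist for nearby surfaces containing the same curves. This gives (a) and (d). Conditions (b) and (c) follow by continuity, using (a) for the inequalities. ∎

The essential step is to show that handles cannot reach the cylinder $r=\Lambda$.

**8.2. Proposition.** *Let $\Lambda\ge2\Lambda_0$. There are $\varepsilon$ and $h_0$, independent of $R$, such that for $\gamma\in\mathcal G$ and $h\ge h_0$, no $M\in\mathcal M(\gamma)$ has a vertical tangent plane in $\{\Lambda/2\le r\le\Lambda\}$.*

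*Proof.* Otherwise there are such points $p_k\in M_k$ with $\varepsilon_k\to0$ and $h_k\to\infty$. The metrics converge to the Euclidean metric.

Suppose the heights $z(p_k)$ are bounded. By lemmas 4.1 and 5.1, a subsequence of the $M_k$ converges to a surface satisfying the hypotheses of theorem 4. It has a vertical tangent plane in $\{r\ge\Lambda/2\}$, which is impossible.

So we may assume $z(p_k)\to\infty$. Translate the $\widehat M_k$ by multiples of $2\pi$ to make the heights bounded. By (3) and proposition 3.1, they subconverge smoothly to a translate of the standard helicoid. This has no vertical tangent plane off $Z$, again a contradiction. ∎

*Proof of theorem 4.2.* Choose $\Lambda\ge\max(2\Lambda_0,\Lambda_1,1)$. Next choose $\varepsilon$ small enough for 3.1, 4.1 and 8.2. Then choose $R\ge R_1$ with $\gamma_0\in\mathcal G$, and finally $h_0$ large enough for 7.1 and 8.2. Let $\gamma_t$, $0\le t\le1$, be the segment from $\gamma_0$ to $\gamma$, and put
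$$\mathcal K=\{(t,M):M\in\mathcal M(\gamma_t)\}.$$
By lemmas 4.1 and 8.1, $\mathcal K$ is open in the set of all pairs $(t,M)$ such that $M$ is a $G$-invariant, embedded, $\gamma_t$-minimal surface with boundary $B$.

We claim that $\mathcal K$ is compact. Given a sequence $(t_k,M_k)\in\mathcal K$, proposition 3.1 gives a smooth subsequential limit of the $\widehat M_k$. Since crossings persist, the limit meets the helicoid and the spheres $z=\pm h$ only in the required curves. Thus the $M_k$ converge smoothly up to the boundary, and the limit satisfies (a), (b) and (d).

By proposition 8.2, each $\widehat M_k$ is a covering of the larger annulus $\Lambda/2\le r\le\pi R-\Lambda/2$. So $f_k$ extends over that annulus, and by (a) it still satisfies $|F-f_k|<\pi$. By A.3, the limit satisfies (c). This proves the claim.

By proposition 7.1, the slice of $\mathcal K$ at $t=0$ is $\mathcal H(\gamma_0)$. Consider a small neighborhood of this slice. By (H1) and lemma 8.1, for large $i$ the $G$-invariant $\gamma^i$-minimal surfaces in that neighborhood are exactly the elements of $\mathcal H(\gamma^i)$. They are nondegenerate and odd in number. Lemma A.4 now shows that $\mathcal M(\gamma)$ is nonempty. ∎

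# Part II: Handles in Euclidean space stay near the axis

We prove theorem 4. The method is the balancing argument of [HTW16, part II], which was developed there for spheres of large radius. We need it for complete surfaces in Euclidean space, and we give a full proof in that setting.

## 9. The setup

Let $M$ be as in theorem 4, and let $S=M\cap H^+$. On $S$ we have $\theta-\pi<z<\theta$. We project $S$ to the universal cover of the punctured plane, with coordinates $(r,\theta)$. For large $r$, the surface $S$ consists of the graph of $f$ over $\theta>0$ and the graph of $-f(r,\pi-\theta)$ over $\theta<\pi$. Let $Q$ be the projection of $S\cap Y$. It consists of $g$ points on the ray $\theta=\pi/2$.

Because $M/\rho_Y$ is a plane, we have:

**(∗)** *If $\Gamma\subset M$ is a simple closed curve disjoint from $\rho_Y\Gamma$, then $\Gamma\cup\rho_Y\Gamma$ bounds a compact part of $M$.*

That compact part lies in the convex hull of its boundary.

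**The forces.** Here is the idea of the proof. Handles far from $Z$ are small catenoidal necks along $Y$. Each is repelled by the axis and attracted by the other necks. The innermost of the distant necks is therefore pushed outward. But (∗) implies that the force on it is zero.

## 10. Catenoidal necks

**10.1. Lemma.** *Let $M_k$ satisfy the hypotheses of theorem 4. Let $p_k\in\overline{S_k}$ be points where the slope of the tangent plane is at least $1$, with $r_k=r(p_k)\to\infty$. Assume that the slope is less than $1$ at all points with $r>2r_k$ whose projections have distance at least $1$ from $Q_k$. Then, along a subsequence:*

1. *the surfaces $S_k/r_k$ converge to the horizontal plane, with multiplicity two over $0<\theta<\pi$;*
2. *for some $b_k\to0$, the surfaces $(S_k-p_k)/b_k$ converge to a catenoid with vertical axis;*
3. *$\operatorname{dist}(p_k,S_k\cap Y)\to0$.*

*Proof.* Dilate by $t=1/r_k$. If $\theta(p_k)$ is unbounded, apply screw motions of $H$ to make it bounded; the line $Y$ is moved along with the surface. In the universal cover, the $S_k$ converge as sets into the plane $z=0$.

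Over $r>2$, outside small disks about $Q_k$, the projection is a covering of each region between the boundary rays. It has as many sheets as it has at infinity: two between the rays, and one elsewhere. The areas are therefore bounded in some open set, and by A.2 they are locally bounded everywhere. By A.1, the limit is the plane with these multiplicities.

Apply the second part of A.1 at $p=\lim p_k$. If $p$ lies on a boundary ray, first extend $S_k$ near $p$ by Schwarz reflection. We obtain scales $b_k'\to0$ at which the surfaces converge to a complete, embedded, nonflat minimal surface $\Sigma$ of finite total curvature, with horizontal ends. Near $p$ the surfaces lie in slabs of thickness $O(t)$, whereas $\Sigma$ lies in no slab. Hence $b_k'=o(t)$.

Choose a simple closed curve in $\Sigma$ that separates one end from the others, and let $\Gamma_k\subset M_k$ be corresponding curves. Suppose that $\operatorname{dist}(p_k,Y)/b_k'\to\infty$. After rescaling by $1/b'_k$, the convex hulls of $\Gamma_k\cup\rho_Y\Gamma_k$ subconverge into a solid cylinder. By (∗), this cylinder contains an end of $\Sigma$, which is impossible.

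Thus $\operatorname{dist}(p_k,Y)=O(b_k')=o(t)$. Since $p_k\in\overline{H^+}$, its original angle tends to $\pi/2$. So no screw motion was needed, and the multiplicity at $p$ is two. By monotonicity, $\Sigma$ has two ends, so it is a catenoid [Sch83]. It is invariant under the half-turn about the limit of $Y$. That line therefore crosses its waist. Taking $b_k=b_k'/t$ proves the lemma. ∎

**10.2. Corollary.** *There is a $\lambda=\lambda(g)\ge1$ such that the slope of $\overline S$ is less than $1$ at every point with $r\ge\lambda$ whose projection has distance at least $1$ from $Q$.*

*Proof.* For a given surface, the slope tends to $0$ uniformly as $r\to\infty$, by the interior gradient estimate. Consider the points where the slope is at least $1$ and whose projections have distance at least $1$ from $Q$. The supremum of $r$ over these points is finite. If it were not uniformly bounded, we could apply lemma 10.1 to points achieving at least half of it. This would contradict conclusion (3). ∎

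In particular, the last hypothesis of lemma 10.1 always holds for large $k$.

## 11. The limit of the height function

Suppose theorem 4 is false. By lemma 10.1, there is a sequence of surfaces whose outermost points on $Y$ tend to infinity. Dilate so that the outermost point has $r=1$. The helicoid becomes $z=t\theta$, with $t\to0$. We omit the index of the sequence and pass to subsequences freely.

Let $q_1,\dots,q_N$ be the distinct nonzero limits of points of $Q$, ordered by increasing $r$. Then $N\ge1$. By corollary 10.2, the upper sheet is the graph of a function
$$f=t\theta-u,\qquad 0<u<\pi t,$$
over $\{r>\lambda t,\ \theta>0\}$ minus the disks of radius $t$ about $Q$. It extends oddly across $\theta=0$, and $|\nabla f|<1$.

Put $d=\min(r,\operatorname{dist}(\cdot,Q))$. Interior estimates give $|\nabla f|\le Ct/d$ and $|\nabla^2f|\le Ct/d^2$ wherever $d\ge4\lambda t$. By the minimal surface equation,
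$$|\nabla u|\le Ct/d,\qquad|\Delta u|\le Ct^3/d^4.\tag{6}$$

Use the conformal coordinate $\zeta=\log r+i\theta$, and set
$$\mathsf G_q(\zeta)=\log\left|\frac{\zeta-\overline{\zeta(q)}}{\zeta-\zeta(q)}\right|,\qquad \omega=\frac t{|\log t|},\qquad\sigma=t^{1/4}.$$

**11.1. Proposition.** *On compact subsets of $\{\theta\geq0\}\setminus\{q_1,\dots,q_N\}$, the functions $u/\omega$ converge in $C^1$ to*
$$U=a_0\theta+\sum_{i=1}^Na_i\mathsf G_{q_i},\qquad a_0,\dots,a_N\ge0.$$

*Proof.* Let $\Omega$ be $\{r>\sigma,\ \theta>0\}$ minus the disks $|\zeta-\zeta(q)|\le\sigma$ for $q\in Q$. In $\Omega$ we have $d\ge\sigma r/C$, so (6) gives $|\Delta_\zeta u|\le C_1t^2r^{-2}$. Consider
$$v=2t\arg(\zeta-\log\sigma)+\frac{\pi t}{|\log\sigma|}\sum_{q\in Q}\mathsf G_q+C_1t^2(\sigma^{-2}-r^{-2}).$$
Each term is nonnegative in $\Omega$. The first equals $\pi t$ on $r=\sigma$, and the second is at least $\pi t$ on the small circles. Hence $u\le v$ on $\partial\Omega$. Since $u-v$ is subharmonic and bounded above, $u\le v$ in $\Omega$.

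On the compact sets in question, $v=O(\omega)$. By (6), $u/\omega$ subconverges in $C^1$ to a nonnegative harmonic function that vanishes on $\theta=0$. Bôcher's theorem and the classification of positive harmonic functions in a half-plane [ABR01, theorems 3.9 and 7.22] give the stated form. ∎

For each $i$, fix a small round disk $D_i$ centered at $q_i$. We take it inside the sector $\pi/4<\theta<3\pi/4$, with closure containing no other $q_j$. Let $\Gamma_i$ be the graph of $f$ over $\partial D_i$. Let $A_i$ be the part of $S$ over $D_i$, so that $\partial A_i=\Gamma_i\cup\rho_Y\Gamma_i$.

**11.2. Proposition.** *The coefficients $a_1,\dots,a_N$ are positive.*

*Proof.* By proposition 11.1, the vertical flux through $\Gamma_i$ is
$$\Phi=\int_{\partial D_i}\partial_\nu f+O(t^3)=2\pi a_i\omega+o(\omega).$$
Also $z>2t/3$ on $\Gamma_i$, and $z<-2t/3$ on $\rho_Y\Gamma_i$. Since $z$ is harmonic on $A_i$, the coarea formula gives
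$$\int_{A_i\cap\{|z|<t/2\}}|\nabla z|^2=t\Phi.\tag{7}$$

Choose points $p\in S\cap Y$ tending to $q_i$. By lemma 10.1, the area ratios of $S$ about $p$ are close to $2$ both at a fixed small radius and at suitable radii that are $o(t)$. By monotonicity, $(S-p)/t$ subconverges to a cone. This cone lies in a horizontal slab, so it lies in the plane $z=0$. Thus $f=o(t)$ at points whose distance from $p$ is $O(t)$.

Consider the horizontal rays from $p$ that make an angle of at least $\pi/4$ with the line $Y$. Beyond distance $2t$, they avoid the disks of radius $t$ about $Q$. Along each of them, $f$ rises from $o(t)$ to more than $t/2$ before the ray leaves $D_i$.

Let $\bar f$ be $f$ truncated at $\pm t/2$, and let $s$ be distance along the ray. The Cauchy–Schwarz inequality gives
$$\int|\partial_s\bar f|^2\,s\,ds\ \ge\ \frac{t^2}{C|\log t|}.$$
Integrate over the rays and use $|\nabla f|<1$. The left side of (7) is then at least $t\omega/C$. Hence $a_i>0$. ∎

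## 12. The flux on the innermost neck

The total flux of $\partial_y$ through $\partial A_1$ is zero. By the symmetry $\rho_Y$, the two boundary curves contribute equally. So the flux through $\Gamma_1$ is zero:
$$\int_{\partial D_1}\Bigl(W\nu_y-\frac{f_\nu f_y}{W}\Bigr)=0,\qquad W=\sqrt{1+|\nabla f|^2}.$$
Here $\nu$ is the outward normal to the disk and $\nu_y$ is its $y$-component. For a disk $D$, define
$$T_D(\phi,\psi)=\int_{\partial D}\bigl(\nabla\phi\cdot\nabla\psi\;\nu_y-\phi_\nu\psi_y-\psi_\nu\phi_y\bigr).$$
This is the flux of a vector field with divergence $-\psi_y\Delta\phi-\phi_y\Delta\psi$. In particular $T_{D_1}(\theta,\theta)=0$. Expanding $W$, we obtain
$$T_{D_1}(u,u)-2t\,T_{D_1}(\theta,u)=O(t^4).\tag{8}$$

**12.1. Lemma.** $T_{D_1}(\theta,u)=O(t^{5/4})$.

*Proof.* On $Y$, take the intervals of radius $\sigma$ about the points of $Q\cap D_1$. Use the components of their union as diameters of disks $D'$. These disks have disjoint interiors and radii at most $g\sigma$. Outside them, (6) gives $|\nabla u|\le Ct/\sigma$ and $|\Delta u|\le Ct^2$. Hence
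$$T_{D_1}(\theta,u)=\sum_{D'}T_{D'}(\theta,u)+O(t^2).$$

Each $D'$ is centered on $Y$. So on $\partial D'$, the gradient of $\theta$ is a constant multiple of $\nabla x$, up to an error $O(\sigma)$. The integrand of $T_{D'}(x,u)$ is, up to sign, the tangential derivative of $u$, so $T_{D'}(x,u)=0$. The error contributes $O(\sigma\cdot(t/\sigma)\cdot\sigma)=O(t^{5/4})$. ∎

*Proof of theorem 4.* Divide (8) by $\omega^2$ and pass to the limit. By lemma 12.1, $T_{D_1}(U,U)=0$.

In $D_1$, write $U=-a_1\log|p-q_1|+U_0$ with $U_0$ harmonic. Shrinking the circle of integration gives
$$T_{D_1}(U,U)=4\pi a_1\,\partial_yU_0(q_1).$$

We compute this derivative along $Y$, using $s=\log r$ and $s_i=\log r(q_i)$. On $Y$ we have $\theta=\pi/2$ and
$$\mathsf G_{q_i}=\tfrac12\log\Bigl(1+\frac{\pi^2}{(s-s_i)^2}\Bigr).$$
Therefore
$$\partial_sU_0(q_1)=\frac{a_1}2+\sum_{i=2}^N\frac{\pi^2a_i}{(s_i-s_1)\bigl((s_i-s_1)^2+\pi^2\bigr)} .$$
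By proposition 11.2 every term is positive. This contradicts $T_{D_1}(U,U)=0$ and proves theorem 4. ∎

# Appendix A. Auxiliary results

**A.1. Compactness** [Whi18, theorem 1.1]. *Let $M_k$ be properly embedded surfaces of locally bounded area and genus, minimal for smoothly converging metrics. A subsequence converges to a smooth, properly embedded minimal surface $M$. On each component of $M$, either the convergence is smooth with multiplicity one, or it is smooth with higher multiplicity off a discrete set. In the second case the component is stable if it is two-sided.*

*Suppose the ambient space is an open subset of $\mathbf R^3$, that $p_k\in M_k$ converges to $p$, and that the tangent planes at $p_k$ do not converge to $T_pM$. Then suitable dilations of a subsequence about $p_k$ converge smoothly to a complete, embedded, nonflat minimal surface of finite total curvature, with ends parallel to $T_pM$.*

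**A.2. Area blow-up** [Whi16, theorem 4.1]. *Consider a sequence of minimal surfaces whose boundaries have locally bounded length. If the set where their areas blow up is contained in a connected, smooth, properly embedded surface, then it is either empty or the whole surface.*

**A.3. Killing graphs** (see [DP23, theorem 2.3]). *A minimal graph along a nowhere vanishing Killing field satisfies interior estimates of all orders, in terms of its oscillation and the local geometry. Thus locally bounded sequences of such graphs subconverge smoothly.*

The last result is a local form of the usual mod 2 degree argument; compare [Whi91].

**A.4. Lemma.** *Let $G$ be a finite group, let $\gamma_t$ ($0\le t\le1$) be a smooth path of $G$-invariant metrics, and let $B$ be a smooth invariant curve. Consider the pairs $(t,M)$ such that $M$ is a compact, embedded, invariant $\gamma_t$-minimal surface with boundary $B$. Let $\mathcal K$ be a compact, open set of such pairs, with slices $\mathcal K_t$.*

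*Suppose there are invariant metrics $\gamma^i\to\gamma_0$ with the following property. In each sufficiently small $C^{2,\alpha}$ neighborhood of $\mathcal K_0$, for large $i$, the invariant $\gamma^i$-minimal surfaces with boundary $B$ are odd in number and have no nonzero invariant Jacobi fields vanishing on $B$. Then $\mathcal K_1$ is nonempty.*

*Proof.* Suppose not. Cover $\mathcal K$ by finitely many small neighborhoods, each a product of a $t$-interval and a $C^{2,\alpha}$ ball of invariant normal graphs. We can arrange that their union $\mathcal U$ has closure disjoint from $\{t=1\}$, and that the only solutions in this closure belong to $\mathcal K$.

Replacing a metric by $e^{2s\phi}$ times itself changes the mean curvature vector, to first order, by $-2s(\nabla\phi)^\perp$. If $v$ is a nonzero invariant Jacobi field on $M$, there is an invariant function $\phi$ with $\int_M\langle\nabla\phi,v\rangle\ne0$: choose one locally and average over $G$. By compactness, there are finitely many invariant functions $\phi_j$ whose normal gradients span the cokernel of the Jacobi operator at every point of $\mathcal K$.

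Fix a large $i$ and consider the metrics
$$e^{2\sum s_j\phi_j}\,(\gamma_t+\gamma^i-\gamma_0)$$
for small $s=(s_j)$. By elliptic estimates, their invariant minimal surfaces in $\overline{\mathcal U}$ form a compact set close to $\mathcal K$. By the implicit function theorem, the solutions $(s,t,M)$ form a smooth manifold with boundary at $t=0$.

By Sard's theorem, for almost every small $s$ the solutions $(t,M)$ form a compact one-manifold, whose boundary is the set of solutions with $t=0$. That set has an even number of elements. But for $s$ small enough, nondegeneracy shows that it has the same number of elements as for $s=0$, and that number is odd. ∎
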